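\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\begin{document}

\title{Complex eigenvalues for supersonic Couette and pipe flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the linear stability of a gas flowing along a channel or a circular pipe. The inviscid problem is a Dirac system in which the regions that are supersonic relative to a wave act as potential lobes of opposite signs. Comparing Bohr-Sommerfeld counts on and off the real axis, we prove that every smooth, strictly monotone flow which is not subsonic in any Galilean frame has exponentially growing modes. No inflection point is needed, and the condition is sharp. The modes survive small viscosity and heat conduction under no-slip conditions. It follows that plane Couette flow and Hagen-Poiseuille flow are linearly unstable for the barotropic Navier-Stokes equations at all large Reynolds numbers, as soon as the velocity varies by more than twice the speed of sound. We obtain corresponding results for a heat-conducting gas.
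\end{abstract}

\maketitle

\section{Introduction}

Consider a gas moving along a plane channel ($n=0$) or a circular pipe ($n=1$) with constant pressure, velocity $U(y)$, density $\rho(y)$ and sound speed $a(y)$. Here $y\in[0,1]$ is the distance to the lower wall or to the axis, and $x$ will denote the longitudinal coordinate. Perturbations $(u,v,p)(y)e^{ik(x-ct)}$ of the velocity and the pressure obey the linearized Euler equations when
\begin{equation}\label{evp}
\begin{gathered}
\rho(ikwu+U'v)+ikp=0,\qquad ik\rho wv+p'=0,\\
ikwp+\rho a^2\big(iku+y^{-n}(y^nv)'\big)=0,\qquad v(0)=v(1)=0,
\end{gathered}
\end{equation}
where $w=U-c$. We call $k>0$ \emph{unstable} if \eqref{evp} has a nontrivial solution in $C^1[0,1]$ with $\im c>0$.

For an incompressible viscous fluid, Romanov \cite{Rom} proved that plane Couette flow is linearly stable at every Reynolds number. Chen, Wei and Zhang \cite{CWZ} proved linear stability of Hagen-Poiseuille flow in a pipe at all large Reynolds numbers. The problem addressed here is whether these two flows remain stable when the fluid is compressible. The rigorous results known to us are of three kinds.
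\begin{itemize}
\item[(a)] Kagei \cite{Kag} proved stability of Couette flow for small Reynolds and Mach numbers. In the absence of walls, Antonelli, Dolce and Marcati \cite{ADM} showed that perturbations grow at most algebraically, at any Mach number.
\item[(b)] Without viscosity, the energy arguments of Blumen \cite{Blu} and Ripa \cite{Rip} give stability under a condition on the vorticity gradient, provided that the flow is subsonic in a suitable frame.
\item[(c)] Instability is known for certain curved profiles. Kagei and Nishida \cite{KN} treated long waves on plane Poiseuille flow, and Yang and Zhang \cite{YZ} treated subsonic viscous boundary layers. Closest to the present paper, Masmoudi, Wang, Wu and Zhang \cite{MWWZ} constructed the inviscid acoustic modes of Mack \cite{Mack} for a class of supersonic boundary layers on the half-line.
\end{itemize}
None of these decides the question, but instability at large Mach number has long been expected. For Couette flow it was found numerically by Satomura \cite{Sat} in the equivalent shallow water problem, and by Glatzel \cite{Gla} and Hu and Zhong \cite{HZ} with viscosity; see also \cite{DEH}. Knessl and Keller \cite{KK} and Balmforth \cite{Bal} derived formal short-wave expansions, and the interpretation by waves of negative energy goes back to Cairns \cite{Cai}. We know of no proof for either viscous flow, nor of a theorem saying that the subsonic condition in (b) is necessary.

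We shall prove both. Our starting point is the work of Hirota and Wittsten \cite{HW} on the semiclassical Zakharov-Shabat operator. There each lobe of the potential produces a Bohr-Sommerfeld sequence of eigenvalues, which a reflection symmetry of the Wronskian pins to an axis. When the sequences of two lobes meet, the eigenvalues stay on the axis if the lobes have the same sign, and leave it if the signs are opposite. In \cite{HW} the sequences meet because the potential is even or odd, and analyticity is used to compute their exponentially small interaction. Problem \eqref{evp} also has two lobes of opposite signs, but in general neither parity nor analyticity. We let $k$ vary so that the sequences are forced to meet, and we replace the computation of the interaction by a count.

\subsection{Statement of results}
We assume that
\begin{itemize}
\item[(i)] $U,\rho,a$ are smooth on the closed cross-section (an interval or a disc), with $\rho,a>0$, and
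\item[(ii)] $U'>0$ on $(0,1)$.
\end{itemize}
Put
$$
m=\rho/y^n,\qquad G=(mU')',\qquad c_-=\min(U+a),\qquad c_+=\max(U-a).
$$
The function $G$ is the generalized vorticity gradient of Lees and Lin \cite{LL}. By (i) it is bounded, also when $n=1$.

\begin{dfn}
For real $c$, the sets $\{U-c>a\}$ and $\{U-c<-a\}$ are called the \emph{upper} and the \emph{lower lobe}. They are nonempty when $c<c_+$ and $c>c_-$, respectively. The flow is \emph{supersonic} if $c_-<c_+$.
\end{dfn}

A lobe need not be connected. Note that the flow fails to be supersonic exactly when $|U-c|\le a$ everywhere for some constant $c$.

Section \ref{s:wkb} contains the WKB analysis of \eqref{evp}. In Section \ref{s:one} we use it to show that one lobe suffices for instability if $G$ has the appropriate sign. This is the mechanism behind the modes in \cite{Mack,MWWZ}.

\begin{thm}\label{t:one}
Suppose that for some $y_0\in(0,1)$ either $G(y_0)>0$ and $U(y_0)<c_+$, or $G(y_0)<0$ and $U(y_0)>c_-$. Then all sufficiently large $k$ outside a countable set are unstable.
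\end{thm}

This says nothing about Couette or Hagen-Poiseuille flow of constant density, for which $G\equiv0$. There the growth has to come from the interaction of the two lobes, which is the subject of Section \ref{s:two}. The outcome is a criterion free of any hypothesis on $G$.

\begin{thm}\label{t:two}
For every supersonic flow, the set of unstable $k$ contains an unbounded open set. If $G\equiv0$ and the flow is not supersonic, then no $k$ is unstable.
\end{thm}

Section \ref{s:visc} concerns the Navier-Stokes-Fourier system in dimension $n+2$,
\begin{equation}\label{nsf}
\begin{gathered}
\partial_t\rho+\dv(\rho\bu)=0,\qquad
\rho(\partial_t+\bu\cdot\nabla)\bu+\nabla P=\nu(\dv\mathbb S+\rho Fe_x),\\
\rho c_V(\partial_t+\bu\cdot\nabla)T+TP_T\dv\bu=\nu\big(\dv(\kappa\nabla T)+\mathbb S:\nabla\bu\big),\\
\mathbb S=\mu\big(\nabla\bu+\nabla\bu^{\mathsf T}-\tfrac2{n+2}(\dv\bu)\mathrm{Id}\big)+\zeta(\dv\bu)\mathrm{Id}.
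\end{gathered}
\end{equation}
Here $\nu$ is the inverse Reynolds number and $F$ is a constant. The pressure $P$ and the specific heat $c_V$ are smooth functions of $(\rho,T)$ with $P_\rho,c_V>0$, while $\mu,\kappa>0$ and $\zeta\ge0$ are smooth functions of $T$. The gas adheres to the walls, and each wall is either held at a fixed temperature or insulated. We include the \emph{barotropic} system, where $P=P(\rho)$, the viscosities are constant, and the equation for $T$ is omitted.

A smooth steady parallel flow $(\rho,Ue_x,T)(y)$, with $\rho,T>0$, satisfies
\begin{equation}\label{steady}
P'=0,\qquad y^{-n}(y^n\mu U')'+\rho F=0,\qquad y^{-n}(y^n\kappa T')'+\mu U'^2=0.
\end{equation}
These equations do not contain $\nu$. The sound speed is given by $a^2=P_\rho+TP_T^2/(\rho^2c_V)$. By a \emph{growing mode} we mean a nontrivial solution $e^{\lambda t+ikx}W(y)$ of the linearization of \eqref{nsf} and its boundary conditions with $\re\lambda>0$. Its density lies in $L^2$, and its velocity and temperature in $H^1$, of the cross-section.

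\begin{thm}\label{t:visc}
Fix a steady parallel flow and $k>0$, and suppose that \eqref{evp} has an eigenvalue $c$ with $\im c>0$. Then for all sufficiently small $\nu>0$ there is a growing mode with wave number $k$, and its exponent $\lambda_\nu$ can be chosen to tend to $-ikc$ as $\nu\to0$.
\end{thm}

The answer to the problem above follows.

\begin{cor}\label{c:main}
Each of the following flows has a growing mode at all sufficiently large Reynolds numbers.
\begin{itemize}
\item[$(1)$] Barotropic plane Couette flow $U=Vy$, and barotropic Hagen-Poiseuille flow $U=V(y^2-1)$, whenever $V>2a$.
\item[$(2)$] Any steady parallel flow of \eqref{nsf} satisfying {\rm(ii)} and $U(1)-U(0)>a(0)+a(1)$.
\item[$(3)$] Plane Couette flow $(n=F=0)$ of an ideal gas with $d\mu/dT\ge0$, when the wall $y=0$ is insulated and $U(1)-U(0)>a(1)$.
\end{itemize}
In case $(3)$ the mode can be taken to have any prescribed period in $x$ outside a countable set.
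\end{cor}

Case (3) is the configuration computed in \cite{DEH,HZ}; the corollary covers every Mach number above one.

\begin{rmk}
Our results concern linear instability only. They give no value for the critical Reynolds number or the growth rate. The threshold $V=2a$ in (1) is exact for \eqref{evp} by Theorem \ref{t:two}. We do not claim that it is exact when $\nu>0$, or for perturbations of pipe flow that are not axisymmetric.
\end{rmk}

\section{WKB analysis}\label{s:wkb}

We fix an open interval $I$ with $\bar I\subset(U(0),U(1))$ and put $Q=\bar I+i[0,1]$. For $c\in\bar I$, the \emph{critical layer} $y_c$ is the solution of $U(y_c)=c$. In this section $k\ge1$.

\subsection{The Dirac system}
Write $v=iky^{-n}\phi$ and $u=-\chi/\rho$. The first equation in \eqref{evp} becomes $p=w\chi-mU'\phi$, and the other two become
\begin{equation}\label{dirac}
\phi'=s\phi+A\chi,\qquad \chi'=(k^2m+b+G/w)\phi-s\chi,
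\end{equation}
where
$$
q^2=1-w^2/a^2,\qquad A=q^2/m,\qquad s=wU'/a^2,\qquad b=mU'^2/a^2.
$$
Equivalently,
\begin{equation}\label{pressure}
p'=k^2mw\phi,\qquad (\phi/w)'=(w^{-2}-a^{-2})p/m.
\end{equation}

To remove the singular term $G/w$, let $\ell(y,c)=\int_0^yG/w\,dy$ for $\im c>0$. Near the critical layer we have $G/w=(G/U')\partial_y\log w$. An integration by parts therefore shows that $c\mapsto\ell(\cdot,c)\in L^2(0,1)$ extends continuously to $Q$. The extension is uniformly bounded near $y=0$, and for real $c$ it satisfies $\ell'=G/w$ away from $y_c$, with
\begin{equation}\label{jump}
\im\ell=\gamma\,\mathbf 1_{\{y>y_c\}},\qquad \gamma=\pi G(y_c)/U'(y_c).
\end{equation}
The function $\psi=\chi-\ell\phi$ turns \eqref{dirac} into
\begin{equation}\label{reg}
\phi'=\sigma\phi+A\psi,\qquad \psi'=(k^2m+\beta)\phi-\sigma\psi,
\end{equation}
with $\sigma=s+A\ell$ and $\beta=b-2s\ell-A\ell^2$. For $Y=(km\phi,\psi)$ this reads
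\begin{equation}\label{Y}
Y'=\begin{pmatrix}-n/y&kq^2\\k&0\end{pmatrix}Y+RY,\qquad
R=\begin{pmatrix}\sigma+\rho'/\rho&0\\ \beta/(km)&-\sigma\end{pmatrix}.
\end{equation}
The matrix $R$ is bounded in $L^1(0,1)$, and is continuous in that norm, for $(c,k)\in Q\times[1,\infty)$. The solution with $Y(0)=(0,1)$ is defined by the Volterra equations
\begin{equation}\label{volt}
\begin{aligned}
Y_1(y)&=\int_0^y(t/y)^n\big(kq^2Y_2+(RY)_1\big)\,dt,\\
Y_2(y)&=1+\int_0^y\big(kY_1+(RY)_2\big)\,dt.
\end{aligned}
\end{equation}
For this solution we set $D(c,k)=\phi(1)$.

\begin{lem}\label{l:D}
The function $D$ is continuous for $\im c>0$ and holomorphic in $c$ there, and its zeros are the eigenvalues of \eqref{evp}. It extends continuously to $Q\times[1,\infty)$, where $|D|\le e^{Ck}$. If $G=0$ near $U^{-1}(\bar I)$, then $D$ is holomorphic in $(c,k)$ near $\bar I\times[1,\infty)$ and real for real $(c,k)$.
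\end{lem}

\begin{proof}
Since $(t/y)^n\le1$, the kernel of \eqref{volt} is dominated by a function of $L^1$ norm $O(k)$. Successive approximation gives existence, uniqueness, the bound, and the stated dependence on parameters. As $Y_1=-i\rho v$, the $C^1$ solutions of the differential equations in \eqref{evp} with $v(0)=0$ are the multiples of this one. Under the last hypothesis, $G/w$ and hence $\ell$ are holomorphic in $c$ near $\bar I$, and real for real $c$.
\end{proof}

\subsection{WKB solutions off the real axis}
If $\im c>0$ then $q^2\notin(-\infty,0]$, so we may choose $q$ with $\re q>0$. Let
$$
\Phi(c)=\int_0^1q(y,c)\,dy.
$$
Since $\im q^2=2a^{-2}\re w\,\im c$, the root $q$ tends to $i|q|$ on the upper lobe and to $-i|q|$ on the lower lobe as $\im c\downarrow0$. This is the sense in which the lobes have opposite signs. Thus $\Phi$ is continuous up to the real axis, where
\begin{equation}\label{actions}
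\im\Phi=S_+-S_-,\qquad S_\pm(c)=\int_{\{\pm(U-c)>a\}}\Big(\frac{(U-c)^2}{a^2}-1\Big)^{1/2}dy.
\end{equation}
The action $S_+$ is positive and strictly decreasing for $c<c_+$. The action $S_-$ is positive and strictly increasing for $c>c_-$.

\begin{lem}\label{l:wkb}
Let $K$ be a compact rectangle in $\{\im c>0\}$. There is $k_K$ such that $D\ne0$ on $K\times[k_K,\infty)$, and every continuous logarithm of $D$ on this set satisfies $\log D=k\Phi(c)+O(\log k)$ as $k\to\infty$.
\end{lem}

\begin{proof}
All estimates are uniform for $c\in K$, where $R$ is bounded. Let $\ve=\min\re q$, $\delta=\ve/(2\max|q|)$ and $z=Y_1/(qY_2)$. As long as $|z-1|\le\delta$, equation \eqref{Y} gives
$$
z'=kq(1-z^2)+O(1/y),\qquad Y_2'/Y_2=kqz+O(1).
$$
Moreover $\re(q(1+z))\ge\ve$ there, so
\begin{equation}\label{ric}
|z-1|'\le-k\ve|z-1|+C/y.
\end{equation}

Put $q_0=q(0,c)$. By \eqref{volt}, as $k\to\infty$ the function $Y(t/k)$ converges locally uniformly in $t\ge0$. The limit is $(q_0\sinh q_0t,\cosh q_0t)$ if $n=0$, and $(q_0I_1(q_0t),I_0(q_0t))$ if $n=1$, where $I_0,I_1$ are modified Bessel functions. For these limits $z\to1$ as $t\to\infty$. We can therefore fix $t_0>C/(\ve\delta)$ so that $|z-1|<\delta$ at $y=t_0/k$ for all large $k$, and so that $Y_2(t_0/k)$ has a nonzero limit.

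By \eqref{ric}, the inequality $|z-1|<\delta$ persists on $[t_0/k,1]$, and $k\int_{t_0/k}^1|z-1|\,dy=O(\log k)$. Integrating $Y_2'/Y_2$ gives a continuous logarithm of $Y_2(1)$ equal to $k\Phi+O(\log k)$. Finally, $D=qzY_2/(km)$ at $y=1$, and two continuous logarithms differ by a constant.
\end{proof}

\subsection{The Wronskian formula}
Let $c\in\bar I$. Replacing $\ell$ by $\re\ell$ in \eqref{reg} gives a real system. Let $(\phi_-,\psi_-)$ be its solution on $[0,y_c]$ given by \eqref{volt}, and let $(\phi_+,\psi_+)$ be its solution on $[y_c,1]$ with value $(0,1)$ at $y=1$. Introduce Pr\"ufer coordinates
$$
\phi_\pm=r_\pm\sin\theta_\pm,\qquad\psi_\pm=r_\pm\cos\theta_\pm,\qquad\theta_-(0)=\theta_+(1)=0,
$$
with $r_\pm>0$. The \emph{total phase} $\Theta(c,k)=\theta_+(y_c)-\theta_-(y_c)$ is continuous in $(c,k)$.

\begin{lem}\label{l:wr}
For $c\in\bar I$ we have $\partial_k\Theta>0$ and, with $r_\pm,\theta_\pm$ evaluated at $y_c$,
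\begin{equation}\label{wr}
D=-r_-r_+\big(\sin\Theta+i\gamma\sin\theta_-\sin\theta_+\big).
\end{equation}
\end{lem}

\begin{proof}
Let $(\phi,\psi)$ be the solution that defines $D$. The pair $(\phi,\psi+i\phi\im\ell)$ solves the real system on each side of $y_c$, and equals $(\phi_-,\psi_-)$ on the left. By \eqref{jump}, its limit at $y_c$ from the right is $(\phi_-,\psi_-+i\gamma\phi_-)$. The system is trace free, so the Wronskian of this pair with $(\phi_+,\psi_+)$ is constant on $(y_c,1]$. Evaluating at both ends gives $D=\phi_-\psi_+-(\psi_-+i\gamma\phi_-)\phi_+$, which is \eqref{wr}.

Next, $r_\pm^2\partial_k\theta_\pm=\psi_\pm\partial_k\phi_\pm-\phi_\pm\partial_k\psi_\pm$ has $y$-derivative $-2km\phi_\pm^2$ and vanishes at the initial point. Hence $\partial_k\theta_-\le0\le\partial_k\theta_+$ at $y_c$. The second inequality is strict, since $A\ne0$ near $y_c$ and therefore $\phi_+\not\equiv0$.
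\end{proof}

\subsection{The Bohr-Sommerfeld count}
In contrast with \eqref{actions}, the total phase counts both lobes with the same sign.

\begin{lem}\label{l:count}
As $k\to\infty$ we have $\Theta=k(S_++S_-)+o(k)$, uniformly for $c\in\bar I$.
\end{lem}

\begin{proof}
By \eqref{volt} there is $t_1>0$ such that $\psi_->0$ on $[0,t_1/k]$ for large $k$. Thus $|\theta_-|<\pi/2$ there. Fix $\ve>0$, and divide $[t_1/k,y_c]$ and $[y_c,1]$ into intervals, whose number is bounded in terms of $\ve$, on each of which one of the conditions
$$
q^2\le-\ve,\qquad|q^2|\le2\ve,\qquad q^2\ge\ve
$$
holds. Take $\tau=\ve^{-1/2}$ in the middle case and $\tau=1/|q|$ in the other two. Let $\alpha$ be the Pr\"ufer angle of $(\tau km\phi_\pm,\psi_\pm)$. This vector lies in the same quadrant as $(\phi_\pm,\psi_\pm)$, so we may take $|\alpha-\theta_\pm|\le\pi/2$. By \eqref{Y},
$$
\alpha'=k\big(\tau q^2\cos^2\alpha-\tau^{-1}\sin^2\alpha\big)+E,\qquad\textstyle\int|E|\,dy=O_\ve(\log k).
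$$

In the first case $\alpha'=-k|q|+E$. In the second, $|\alpha'|\le2k\sqrt\ve+|E|$. In the third, $\alpha'=k|q|\cos2\alpha+E$. In that case, for $\alpha$ to move by $2\pi$ in either direction it must cross an interval of length $\pi/2$ against the first term, and each such crossing uses at least $\pi/2$ of $\int|E|\,dy$. Its net change is therefore $O_\ve(\log k)$. Summing over the intervals,
$$
\Theta=k(S_++S_-)+O(k\sqrt\ve)+O_\ve(\log k),
$$
and $\ve$ was arbitrary.
\end{proof}

If there are no unstable eigenvalues, the asymptotics of Lemma \ref{l:wkb} reach the real axis in an averaged sense. The following is proved in the appendix.

\begin{prop}\label{p:phase}
Let $k\to\infty$ through values that are not unstable. Suppose that for each of them $D(\cdot,k)$ either has no zero on $I$ or extends holomorphically across $I$. Let $L_k$ be logarithms of $D(\cdot,k)$ on $\{\im c>0\}$ such that $L_k/k\to\Phi$ locally uniformly. Then
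$$
k^{-1}\im L_k(\,\cdot+i0)\to S_+-S_-\quad\text{in }\mathcal D'(I).
$$
\end{prop}

\section{Eigenvalues produced by one lobe}\label{s:one}

Here we assume that $G(y_c)\ne0$ for all $c\in\bar I$. We first show that real eigenvalues are rare, because the sequences of the two lobes move in opposite directions.

\begin{lem}\label{l:real}
The function $D$ has at most countably many zeros in $\bar I\times[1,\infty)$.
\end{lem}

\begin{proof}
For $f$ on $(0,y_c)$ define
$$
\mathcal Q^-_{c,k}(f)=\int_0^{y_c}\frac{k^{-2}|f'|^2+|f|^2}{mw^2}\,dy,
$$
on the domain where this is finite. Such $f$ vanish at $y_c$, and the domain embeds compactly in $L^2(dy/(ma^2))$. Let $E_j^-(c,k)$ be the eigenvalues of the form in this space, in increasing order. Define $E_j^+(c,k)$ in the same way on $(y_c,1)$.

Suppose that $c\le c'$, $k\le k'$ and $(c,k)\ne(c',k')$. Extending $f\ne0$ by zero, we have $\mathcal Q^-_{c',k'}(f)<\mathcal Q^-_{c,k}(f)$. The min-max principle gives $E_j^-(c',k')<E_j^-(c,k)$. Likewise $E_j^+(c',k')<E_j^+(c,k)$ if instead $c\ge c'$. It follows that, for each pair $(i,j)$, the equations $E_i^-=E_j^+=1$ have at most one solution $(c,k)$.

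Now let $D(c,k)=0$. Since $\gamma\ne0$, formula \eqref{wr} gives $\sin\Theta=0$ and $\sin\theta_-\sin\theta_+=0$, so $\phi_-(y_c)=\phi_+(y_c)=0$. By \eqref{reg}, $\phi_\pm=O(|y-y_c|)$. Hence the corresponding $\chi_\pm$ are bounded. So are $p_\pm/w$ and $p_\pm'/w$, where $p_\pm=w\chi_\pm-mU'\phi_\pm\not\equiv0$. Thus $p_\pm$ lies in the form domain.

Multiply the second equation in \eqref{pressure} by $\bar f$, with $f$ in the form domain, and integrate by parts. The boundary term $\phi_\pm\bar f/w$ vanishes at $y_c$ and at the walls. It also vanishes on the axis of the pipe, where $\phi_-=O(y^2)$ and $f=O(|\log y|^{1/2})$. We find that $p_\pm$ is an eigenfunction of $\mathcal Q^\pm_{c,k}$ with eigenvalue $1$. So $E_i^-=E_j^+=1$ for some $(i,j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:one}]
Let $e=\sgn G(y_0)$. Choose $I\ni U(y_0)$ so small that $\sgn\gamma=e$ on $\bar I$, and so that $\bar I\subset(-\infty,c_+)$ if $e=1$ and $\bar I\subset(c_-,\infty)$ if $e=-1$. Let $\mathcal N$ be the countable set of $k$ for which $D(\cdot,k)$ has a zero on $\bar I$. Suppose that there is a sequence of $k\notin\mathcal N$, tending to infinity, none of which is unstable.

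On $I$ we compare the two nonvanishing functions
$$
Z=\sin\Theta+i\gamma\sin\theta_-\sin\theta_+,\qquad Z_0=\sin\Theta+ie\cos\Theta.
$$
They have the same real part. Where it vanishes, $\im Z=\gamma\cos\Theta\sin^2\theta_-$ has the sign of $\im Z_0$. Hence $Z/Z_0$ never meets $(-\infty,0]$. Since $Z_0=ie\exp(-ie\Theta)$, formula \eqref{wr} shows that any continuous argument of $D(\cdot,k)$ on $I$ satisfies
$$
|\arg D+e\Theta-C_k|<\pi
$$
for some constant $C_k$.

Choose logarithms as in Proposition \ref{p:phase}, which is possible by Lemma \ref{l:wkb}. Divide the last inequality by $k$ and test against functions of mean zero. By Proposition \ref{p:phase} and Lemma \ref{l:count}, the function $S_+-S_-+e(S_++S_-)$ is constant on $I$. This function is $2S_+$ if $e=1$ and $-2S_-$ if $e=-1$. In both cases it is strictly monotone on $I$, a contradiction.
\end{proof}

\section{Eigenvalues produced by two lobes}\label{s:two}

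We now turn to the case where the critical layer has no effect. The Wronskian is then real on the real axis, as in \cite{HW}, and eigenvalues can leave the axis only by splitting.

\begin{prop}\label{p:two}
Suppose that $\bar I\subset(c_-,c_+)$ and that $G=0$ near $U^{-1}(\bar I)$. Then there are arbitrarily large unstable $k$.
\end{prop}

\begin{proof}
Suppose that no $k\ge k_0$ is unstable, where $k_0\ge1$. Put $S=S_++S_-$, which is positive on $\bar I$. Since $\gamma=0$, the quantization condition $D=0$ for $c\in I$ is
$$
\Theta(c,k)\in\pi\Z.
$$
Choose an integer $j_0$ with $j_0\pi>\max_{\bar I}\Theta(\cdot,k_0)$. By Lemmas \ref{l:wr} and \ref{l:count}, for each $j\ge j_0$ and $c\in I$ the equation $\Theta=j\pi$ has exactly one solution $k=K_j(c)>k_0$. The functions $K_j$ are continuous, and $K_j<K_{j+1}$. At these zeros
$$
\partial_kD=-r_-r_+\cos\Theta\,\partial_k\Theta\ne0.
$$
By Lemma \ref{l:D} and the implicit function theorem, $K_j$ extends holomorphically to a neighborhood of $I$, with $D(c,K_j(c))=0$.

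We claim that $K_j'$ has no zero on $I$. The function $K_j$ is not constant, since $D(\cdot,k)\not\equiv0$ for $k\ge k_0$. Near a critical point $c_*\in I$, the set where $K_j$ is real would consist of at least four arcs issuing from $c_*$, placed symmetrically about the real axis. One of them would enter the upper half-plane and produce unstable $k>k_0$. This proves the claim. In particular, the zeros of $D(\cdot,k)$ on the graphs of the $K_j$ are simple.

Let $L$ be a continuous logarithm of $D$ on $\{\im c>0\}\times[k_0,\infty)$. By Lemma \ref{l:wkb}, $L/k\to\Phi$ locally uniformly. The logarithm extends continuously to each of the connected sets
$$
\Sigma_j=\{(c,k):c\in I,\ K_j(c)<k<K_{j+1}(c)\}.
$$
Since $D$ is real there, $\im L$ has a constant value $B_j\in\pi\Z$ on $\Sigma_j$. As $K_{j+1}'\ne0$, one can pass from $\Sigma_j$ to $\Sigma_{j+1}$ by varying $c$ through a simple zero of $D(\cdot,k)$. Hence $|B_{j+1}-B_j|=\pi$.

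Let $B$ be the piecewise linear function with $B(j\pi)=B_j$. It is Lipschitz with constant $1$. On $\Sigma_j$ we have $j\pi<\Theta<(j+1)\pi$, so Lemma \ref{l:count} gives
$$
\im L(c+i0,k)=B(kS(c))+o(k)
$$
uniformly for $c\in I$ away from the zeros of $D$. The functions $c\mapsto B(kS(c))/k$ are bounded and equicontinuous. By Proposition \ref{p:phase} they converge to $S_+-S_-$ as distributions, and therefore pointwise. We conclude that
$$
\lim_{t\to\infty}\frac{B(t)}t=\frac{S_+(c)-S_-(c)}{S_+(c)+S_-(c)}\qquad\text{for every }c\in I.
$$
The left side does not depend on $c$. The right side is strictly decreasing, because $S_+/S_-$ is. This contradiction proves the proposition.
\end{proof}

\begin{rmk}
The last step has a simple meaning. Without splitting, the $j$th eigenvalue would have to belong to the same lobe for every $c$. But the share of eigenvalues supplied by the upper lobe is $S_+/(S_++S_-)$, and this changes with $c$.
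\end{rmk}

\begin{proof}[Proof of Theorem \ref{t:two}]
Suppose that $c_-<c_+$, and note that $U(0)<c_-$ and $c_+<U(1)$. If $G(y_c)\ne0$ for some $c\in(c_-,c_+)$, then Theorem \ref{t:one} applies, whatever the sign of $G(y_c)$. Otherwise Proposition \ref{p:two} applies. So there are arbitrarily large unstable $k$. For large $k$ we have $D(\cdot,k)\not\equiv0$ by Lemma \ref{l:wkb}, and Hurwitz's theorem shows that instability is an open condition.

The second statement follows from the energy argument of \cite{Blu,Rip}, which we include. Let $G\equiv0$, and choose $c_*$ so that $w_*=U-c_*$ satisfies $|w_*|\le a$. Let $(u,v,p)$ solve \eqref{evp} with $\im c>0$, and write $d\omega=y^ndy$. Multiplying the equations and integrating by parts gives
\begin{align*}
k\im c\int\Big(\rho|u|^2+\rho|v|^2+\frac{|p|^2}{\rho a^2}\Big)d\omega&=-\re\int\rho U'v\bar u\,d\omega,\\
2k\im c\,\re\int\frac{w_*p\bar u}{a^2}\,d\omega&=\re\int\Big[\rho U'v\bar u+w_*\bar v\Big((\rho u)'-\frac{U'p}{a^2}\Big)\Big]d\omega.
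\end{align*}
By \eqref{dirac}, $(\rho u)'-U'p/a^2=ik\rho v$, so the sum of the right sides is zero. The sum of the left sides is at least $k\im c\int\rho|v|^2d\omega$. Hence $v=0$, and then $u=p=0$ by \eqref{dirac}.
\end{proof}

\section{Viscous flows}\label{s:visc}

We split the linearized operator into a dissipative part and a relatively compact part, in the spirit of Albritton, Bru\'e and Colombo \cite{ABC}. The observation that makes this work in the presence of no-slip walls is that the non-dissipative terms involve only $v$. This component is controlled in $H^1$ by the continuity equation, uniformly in $\nu$.

Fix $k$. Let $W=(\varrho,u,v,\vartheta)$ be the perturbation of density, velocity and temperature, taken axisymmetric and without swirl if $n=1$. This class is preserved by the linearized equations. For the barotropic system, omit $\vartheta$ throughout. Write
$$
p=P_\rho\varrho+P_T\vartheta,\qquad d=iku+y^{-n}(y^nv)',\qquad \mathbf b=(\rho',U',0,T').
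$$
Let $(\cdot,\cdot)$ be the scalar product of $L^2=L^2(y^ndy)$, and let $\mathcal H$ be the space of $W$ with the scalar product
$$
\langle W,\tilde W\rangle=\Big(\frac{P_\rho}{\rho}\varrho,\tilde\varrho\Big)+(\rho u,\tilde u)+(\rho v,\tilde v)+\Big(\frac{\rho c_V}T\vartheta,\tilde\vartheta\Big).
$$
Let $\mathcal V\subset\mathcal H$ consist of those $W$ whose velocity and temperature lie in $H^1$ of the cross-section, with the velocity vanishing on all walls and $\vartheta$ vanishing on the walls of fixed temperature.

Multiply the linearized equations by the complex conjugates of $P_\rho\tilde\varrho/\rho$, $(\tilde u,\tilde v)$ and $\tilde\vartheta/T$, and integrate. The result is the case $g=v$ of the problem
\begin{equation}\label{weak}
\langle(\lambda+ikU)W,\tilde W\rangle+(d,\tilde p)-(p,\tilde d)+\nu\,\mathfrak a(W,\tilde W)=-\langle g\mathbf b,\tilde W\rangle,\qquad\tilde W\in\mathcal V.
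\end{equation}
The form $\mathfrak a$ comes from the terms multiplied by $\nu$ in \eqref{nsf}. It is independent of $\nu$ and $\lambda$, and bounded on $\mathcal V$. Its principal part consists of the viscous dissipation and the form of $\kappa|\nabla\vartheta|^2/T$, and each remaining term contains at most one derivative. For a velocity field $\bu$ vanishing on the walls, integration by parts shows that the viscous dissipation is at least $(\min\mu)\|\nabla\bu\|^2$. Hence
\begin{equation}\label{garding}
\re\mathfrak a(W,W)\ge C^{-1}\|W\|_{\mathcal V}^2-C\|W\|_{\mathcal H}^2.
\end{equation}

The real part of $(d,p)-(p,d)$ is zero. By \eqref{garding} and the Lax-Milgram theorem, \eqref{weak} has a unique solution $W\in\mathcal V$ for $g\in L^2$ and $\re\lambda>2C\nu$, and it depends holomorphically on $\lambda$. Define $\mathcal T_\nu(\lambda)g$ to be its component $v$. A nonzero fixed vector of $\mathcal T_\nu(\lambda)$ gives a growing mode.

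\begin{lem}\label{l:limit}
As $\nu\to0$, the operators $\mathcal T_\nu(\lambda)$ on $L^2$ converge in norm, locally uniformly for $\re\lambda>0$, to a holomorphic family $\mathcal T_0(\lambda)$ of compact operators with $\|\mathcal T_0(\lambda)\|\le C'/\re\lambda$. Here $\mathcal T_0(\lambda)g$ is the component $v$ of the unique solution of \eqref{weak} with $\nu=0$ such that $W\in\mathcal H$ and $ve_y\in H^1_0$.
\end{lem}

\begin{proof}
Taking $\tilde W=W$ in \eqref{weak} gives
$$
\re\lambda\,\|W\|_{\mathcal H}+\sqrt{\nu\re\lambda}\,\|W\|_{\mathcal V}\le C'\|g\|.
$$
Taking $\tilde W=(\tilde\varrho,0,0,0)$, and noting that the continuity equation has no viscous term, we get
$$
(\lambda+ikU)\varrho+\rho d=-\rho'g.
$$
Thus $y^{-n}(y^nv)'$ is bounded in $L^2$ by a multiple of $\|g\|$, for $\lambda$ in a compact set. Its norm equals the $L^2$ norm of the gradient of $ve_y$ on the cross-section, so $ve_y$ is bounded in $H_0^1$.

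Now let $\nu_j\to0$, $\lambda_j\to\lambda$ with $\re\lambda>0$, and $g_j\rightharpoonup g$ in $L^2$. Along a subsequence, $W_j$ converges weakly in $\mathcal H$ and $v_je_y$ converges weakly in $H^1_0$. By Rellich's theorem $v_j$ converges strongly in $L^2$. Since $\nu_j\mathfrak a(W_j,\tilde W)=O(\sqrt{\nu_j})$, the limit solves \eqref{weak} with $\nu=0$.

In that equation the only component of $\tilde W$ that is differentiated is $\tilde v$. By density we may take $\tilde W=W$, which gives uniqueness. The operator $\mathcal T_0(\lambda)$ is therefore well defined and continuous in $\lambda$, and the bounds above show that it is compact. Both $\mathcal T_{\nu_j}(\lambda_j)g_j$ and $\mathcal T_0(\lambda_j)g_j$ converge strongly to $\mathcal T_0(\lambda)g$. Every bounded sequence $g_j$ has a weakly convergent subsequence, so locally uniform convergence in norm follows. Hence $\mathcal T_0$ is holomorphic.
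\end{proof}

\begin{proof}[Proof of Theorem \ref{t:visc}]
Let $(u,v,p)$ be the eigenfunction, and put $\lambda_0=-ikc$. Then $v\ne0$ by \eqref{dirac}. Define
$$
\varrho=-\frac{\rho d+\rho'v}{ikw},\qquad\vartheta=-\frac1{ikw}\Big(T'v+\frac{TP_T}{\rho c_V}d\Big).
$$
Since $P_\rho\rho'+P_TT'=0$, we have $P_\rho\varrho+P_T\vartheta=-\rho a^2d/(ikw)=p$. So $W$ solves \eqref{weak} with $\nu=0$ and $g=v$, that is, $\mathcal T_0(\lambda_0)v=v$.

The operator $1-\mathcal T_0(\lambda)$ is invertible for large $\re\lambda$. By the analytic Fredholm theorem it is invertible on every sufficiently small circle about $\lambda_0$. On such a circle, $(1-\mathcal T_\nu)^{-1}$ is uniformly bounded for small $\nu$ by Lemma \ref{l:limit}. Suppose that $1-\mathcal T_\nu$ were invertible in the whole disc for a sequence $\nu\to0$. The maximum principle would then bound $(1-\mathcal T_\nu(\lambda_0))^{-1}$ uniformly, although $(1-\mathcal T_\nu(\lambda_0))v\to0$. Hence, for all small $\nu$, the compact operator $\mathcal T_\nu(\lambda)$ has the eigenvalue $1$ at some point $\lambda_\nu$ of the disc. The disc is arbitrarily small, and the theorem follows.
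\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
By Theorem \ref{t:visc} it suffices to find an unstable $k$. In case (2) we have $c_+\ge U(1)-a(1)>U(0)+a(0)\ge c_-$, so Theorem \ref{t:two} applies. The flows in (1) have constant $\rho$ and $a$, solve \eqref{steady} with $F=0$ and $F=-4\mu V/\rho$ respectively, and satisfy the same inequality.

In case (3), \eqref{steady} shows that $\mu U'$ and $\rho T$ are positive constants. Moreover $(\kappa T')'<0$ and $T'(0)=0$, so $T'<0$ on $(0,1]$. Thus $\rho U'$ is a positive multiple of $1/(T\mu(T))$, and $G>0$ on $(0,1)$. For small $y_0$ we have $U(y_0)<U(1)-a(1)\le c_+$, so Theorem \ref{t:one} applies. For all but countably many periods $l$, the set $(2\pi/l)\Z$ avoids the exceptional set of that theorem, and therefore contains an unstable $k$.
\end{proof}

\appendix

\section{Boundary values of the phase}

\begin{proof}[Proof of Proposition \ref{p:phase}]
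Write $c=\xi+i\eta$, and let $f\in C_c^\infty(I)$ be real. By Lemma \ref{l:D}, the function $F_k=C+1-L_k/k$ maps the interior of $Q$ into the right half-plane. It is bounded uniformly in $k$ at the center $c^0$ of $Q$.

The hyperbolic metric of $Q$ has density at most $2/\operatorname{dist}(c,\partial Q)$. For $\xi\in\operatorname{supp}f$ and $0<\eta\le1/2$, the hyperbolic distance from $c^0$ to $c$ is therefore at most $2\log(1/\eta)+O(1)$. The hyperbolic metric of the right half-plane dominates $|dF|/|F|$, so the Schwarz-Pick lemma gives
\begin{equation}\label{sp}
|L_k(c)|/k\le C_f\,\eta^{-2}
\end{equation}
for these $c$, uniformly in $k$.

Let $h$ be a smooth function that equals $1$ near $0$ and vanishes for $\eta\ge1/2$. Put
$$
\tilde f(\xi+i\eta)=\big(f(\xi)+i\eta f'(\xi)-\tfrac12\eta^2f''(\xi)\big)h(\eta),
$$
so that $\bar\partial\tilde f=O(\eta^2)$. For fixed $k$, the function $L_k(\cdot+i\eta)$ converges in $L^1_{\rm loc}(I)$ as $\eta\downarrow0$. Indeed, by hypothesis $L_k$ is continuous up to $I$, except possibly for isolated logarithmic singularities. Stokes' formula now gives
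$$
\frac1k\int_IL_k(\xi+i0)f(\xi)\,d\xi=2i\iint_Q\frac{L_k}k\,\bar\partial\tilde f\,d\xi\,d\eta,
$$
and the same identity holds with $\Phi$ in place of $L_k/k$. By \eqref{sp} the integrands on the right are uniformly bounded, and they converge pointwise to $\Phi\,\bar\partial\tilde f$. The left side therefore tends to $\int_I\Phi f\,d\xi$. It remains to take imaginary parts and use \eqref{actions}.
\end{proof}

\end{document}
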